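\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\i}{\mathrm i}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\bX}{\mathbf X}
\newcommand{\bS}{\mathbf S}
\newcommand{\bD}{\mathbf D}
\newcommand{\vA}{\mathcal A}
\newcommand{\vB}{\mathcal B}
\newcommand{\vC}{\mathcal C}
\newcommand{\vD}{\mathcal D}
\newcommand{\vE}{\mathcal E}
\newcommand{\vG}{\mathcal G}
\newcommand{\vK}{\mathcal K}
\newcommand{\vL}{\mathcal L}
\newcommand{\vO}{\mathcal O}
\newcommand{\vT}{\mathcal T}
\newcommand{\vU}{\mathcal U}
\newcommand{\fD}{\mathfrak D}
\newcommand{\mean}{\mathfrak m}
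\DeclarePairedDelimiter\inp\langle\rangle
\DeclarePairedDelimiter\norm\lVert\rVert
\DeclareMathOperator*{\slim}{s-lim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Stationary completeness and the exponent $\sqrt3-1$]{Stationary
completeness for long-range $N$-body systems;\\ sharpness of the exponent
$\sqrt3-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all non-threshold energies are stationary complete for $N$-body
Schr\"odinger operators with pair-potentials of order $|x|^{-\mu}$,
$\mu>\sqrt3-1$, for every $N$. This is a conjecture of Skibsted, previously
known for $N=3$ and for short-range interactions. In particular the $N$-body
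Coulomb scattering matrix is unitary and strongly continuous at each such
energy. We also show that the exponent of Enss and Derezi\'nski cannot be
lowered: there is a system of three particles on a line which obeys the decay
conditions for every $\mu<\sqrt3-1$ and is not asymptotically complete. The
earlier counterexamples, due to Yafaev, require $\mu<1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper answers two questions on the scattering of $N$ quantum particles
with pair-potentials of order $|x|^{-\mu}$. The first is the conjecture of
Skibsted \cite{Sk1} that for $\mu>\sqrt3-1$ every non-threshold energy is
\emph{stationary complete}. It was proved for $N=3$ in \cite{Sk3} and for
short-range potentials in \cite{Sk2}. We prove it in general. The second
question is whether the restriction $\mu>\sqrt3-1$, which goes back to
\cite{En,De}, is a feature of the methods or of the problem. We show that below
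this exponent even asymptotic completeness can fail.

We first describe the results for the standard particle models. The general
statements are Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Atomic $N$-body model, results}

Let
\[
H=-\sum_{j=1}^N\frac1{2m_j}\Delta_{x_j}+\sum_{i<j}q_iq_j|x_i-x_j|^{-1},
\qquad x_j\in\R^n,\ n\ge3,
\]
act on $L^2(\bX)$, where $\bX=\{\sum m_jx_j=0\}$ carries the metric
$\sum2m_j|x_j|^2$. A cluster decomposition $a$ splits $x\in\bX$ into an
internal part $x^a\in\bX^a$ and an inter-cluster part $x_a\in\bX_a$, and it
defines an internal Hamiltonian $H^a$. A \emph{channel} is a triple
$\alpha=(a,\lambda^\alpha,u^\alpha)$, where $a$ has at least two clusters and
$u^\alpha$ is a member of a fixed orthonormal basis of the eigenvectors of
$H^a$, with eigenvalue $\lambda^\alpha$. The numbers $\lambda^\alpha$ form the
set $\vT(H)$ of thresholds. Put
\[
\vT_{\rm p}(H)=\vT(H)\cup\sigma_{\rm pp}(H),\qquad
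\vE=(\min\vT(H),\infty)\setminus\vT_{\rm p}(H).
\]

The channel wave operators are
\begin{equation}\label{eq:wave}
W_\alpha^\pm=\slim_{t\to\pm\infty}\e^{\i tH}
\big(u^\alpha\otimes\e^{-\i S_a^\pm(p_a,t)-\i t\lambda^\alpha}(\cdot)\big),
\end{equation}
where $S_a^\pm$ is a long-range modification of $tp_a^2$. Let $\bS_a$ be the
unit sphere of $\bX_a$, and let
$F_\alpha:L^2(\bX_a)\to L^2((\lambda^\alpha,\infty);L^2(\bS_a))$ be the
Fourier diagonalization of $p_a^2+\lambda^\alpha$. The \emph{restricted channel
wave operators} are given by
\begin{equation}\label{eq:Gamma}
\Gamma_\alpha^\pm(\lambda)\psi=\big(F_\alpha(W_\alpha^\pm)^*\psi\big)(\lambda).
\end{equation}
A priori this makes sense for almost all $\lambda$. By \cite{Sk1}, for $\psi$
in the space $L^2_\infty$ of rapidly decaying functions it has a weakly
continuous version on $\vE\cap(\lambda^\alpha,\infty)$. Write
$\delta(H-\lambda)=\pi^{-1}\Im(H-\lambda-\i0)^{-1}$.

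\begin{defn}[\cite{Sk1,Sk3}]\label{def:complete}
We call $\lambda\in\vE$ stationary complete if
\begin{equation}\label{eq:Parseval}
\sum_{\lambda^\alpha<\lambda}\norm{\Gamma_\alpha^\pm(\lambda)\psi}^2
=\inp{\psi,\delta(H-\lambda)\psi}\quad\text{for all }\psi\in L^2_\infty .
\end{equation}
\end{defn}

\begin{thm}\label{thm:atom}
For the atomic Hamiltonian with any number of particles, every $\lambda\in\vE$
is stationary complete.
\end{thm}

The consequences of \eqref{eq:Parseval} were worked out in \cite{Sk1}, see also
\cite[Section 2.2]{Sk3}. They now hold at every $\lambda\in\vE$:
\begin{enumerate}[I)]
\item The scattering matrix is unitary on the open channels and strongly
continuous in $\lambda$. It is characterized by the asymptotics of generalized
eigenfunctions.
\item The operators $\Gamma_\alpha^\pm(\lambda)$ are strongly continuous in
$\lambda$.
\item To leading order at infinity, $(H-\lambda-\i0)^{-1}\psi$ is a sum of
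outgoing spherical waves, one for each open channel.
\end{enumerate}

The proof works for all $\mu>\sqrt3-1$. Our second result shows that this is
the right range.

\begin{thm}\label{thm:sharp}
For three particles on a line with any given masses there are smooth
pair-potentials with
\[
V_{ij}^{(k)}(x)=\vO(|x|^{-\mu-k})\quad\text{for all }k\ge0\text{ and all }
\mu<\sqrt3-1,
\]
for which the channel wave operators exist but are not complete. The identity
\eqref{eq:Parseval} fails for almost every $\lambda>0$.
\end{thm}

\subsection{Comparison with the literature and discussion}

Asymptotic completeness for $\mu>\sqrt3-1$ is due to Enss \cite{En} for $N=3$
and to Derezi\'nski \cite{De} for all $N$. It is equivalent to
\eqref{eq:Parseval} for almost all $\lambda$. The case $N\ge4$ of Theorem
\ref{thm:atom} is stated as an open problem in \cite{Sk2,Sk3}. Our proof does
not use the completeness theorem of \cite{De}.

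Several ingredients are borrowed. The conical decomposition uses Yafaev's
homogeneous functions \cite{Ya1}. Cluster sizes are controlled by
Derezi\'nski's observables \cite{De}, with time replaced by $\inp x$ as in
\cite{Sk1}. The comparison with a separable Hamiltonian, followed by the Borel
calculus for $H^a$, is the strategy of \cite{Sk2,Sk3}.

The obstacle for $N\ge4$ is the part of the resolvent in which a cluster is
large, but still small compared with $|x|$. For $N=3$ this part is governed by a
one-body operator \cite{Sk3}. We show instead that it carries no flux. To this
end we make the outgoing solutions at a fixed energy into a Hilbert space and
prove two general lemmas on observables with almost positive commutator, Lemmas
\ref{lem:Fatou} and \ref{lem:transfer}. They make an induction over the
collision planes possible.

For $\mu<1/2$ Yafaev \cite{Ya2} constructed three-body systems with an extra
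channel, in which a pair slowly grows in the field of a receding third
particle. For $1/2<\mu\le\sqrt3-1$, three-body completeness is known under
additional hypotheses such as sign or virial conditions, see
\cite{Ge,Sk4} and the references there. To our knowledge the general case was
open. Our example has the same Born--Oppenheimer structure as Yafaev's, but the
pair grows by another mechanism. It tunnels through a very sparse sequence of
wells, and each step is an adiabatic passage in a two-level system.

We do not decide the single value $\mu=\sqrt3-1$, although Theorem \ref{thm:B}
misses it only by an arbitrarily slowly growing factor. The example is given
only for one-dimensional particles.

\section{Preliminaries}

\subsection{$N$-body Hamiltonians, assumptions and notation}

Let $\bX$ be a Euclidean space and $\{\bX_a\}_{a\in\vA}$ a finite family of
subspaces, the \emph{collision planes}, which is closed under intersection and
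contains $\bX_{a_{\min}}=\bX$ and $\bX_{a_{\max}}=\{0\}$. We write $b\le a$ if
$\bX_b\supseteq\bX_a$, and we put $\vA_1=\vA\setminus\{a_{\max}\}$,
$\bX^a=\bX_a^\perp$, $d_a=\dim\bX_a$ and
\[
\bX_a'=\bX_a\setminus\bigcup_{b\not\le a}\bX_b,\qquad\bS_a'=\bS_a\cap\bX_a'.
\]
The components of $x$ in $\bX^a$ and $\bX_a$ are $x^a=\pi^ax$ and $x_a$. With
$p=-\i\nabla$ and $V_{a_{\min}}=0$, let
\[
H=p^2+\sum_{b\in\vA}V_b(x^b),\qquad H^a=(p^a)^2+\sum_{b\le a}V_b(x^b),\qquad
H_a=H^a+p_a^2 .
\]

\begin{cond}\label{cond}
For some $\mu\in(0,1)$ each $V_b$ is a sum $V^b_{\rm sr}+V^b_{\rm lr}$ of real
functions such that:
\begin{enumerate}[(1)]
\item $V^b_{\rm sr}$ is compact and $|x^b|^{1+\mu}V^b_{\rm sr}$ is bounded from
$H^2(\bX^b)$ to $L^2(\bX^b)$;
\item $V^b_{\rm lr}$ is smooth and
$\partial^\gamma V^b_{\rm lr}=\vO(|x^b|^{-\mu-|\gamma|})$ for all $\gamma$;
\item $\mu>\sqrt3-1$.
\end{enumerate}
\end{cond}

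This is the condition of \cite{Sk1,Sk3}. Channels, thresholds and $\vE$ are
defined as in the introduction, with $a\in\vA_1$. The set $\vT_{\rm p}(H)$ is
closed and countable. We write $R(z)=(H-z)^{-1}$.

Let $r=\inp x=(1+|x|^2)^{1/2}$, $L^2_s=r^{-s}L^2$, $H^k_s=r^{-s}H^k$ and
$L^2_\infty=\bigcap_sL^2_s$. Inner products are antilinear in the first
argument. The Besov space $\vB$ is the one whose dual $\vB^*$ has the norm
$\sup_{L\ge1}L^{-1/2}\norm{1_{\{|x|<L\}}u}$. The subspace $\vB_0^*$ consists of
those $u$ for which this quotient tends to $0$.

A \emph{symbol of order $t$} is a smooth function with
$\partial^\gamma\varphi=\vO(r^{t-|\gamma|})$ for all $\gamma$. An operator has
\emph{order} $t$, written $T=\vO(r^t)$, if it is bounded from $L^2_s$ to
$L^2_{s-t}$ for all $s$. By interpolation it then acts in the same way on
weighted Besov spaces \cite[Theorem 14.1.4]{Ho}. The order of an operator from
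$H^k$ to $H^l$ is defined similarly. We call $T$ \emph{short-range} if it has
some order $t<-1$, and we write $S\equiv T$ if $S-T$ is short-range.

Fix a smooth non-decreasing function $\theta$, equal to $0$ on $(-\infty,1]$
and to $1$ on $[2,\infty)$, such that $\bar\theta=(1-\theta^2)^{1/2}$ and
$(\theta\theta')^{1/2}$ are smooth. Put $\theta_L=\theta(r/L)$ and
$\eta_L=1-\theta_L$. For a real vector field $w$ let
\[
M[w]=w\cdot p+p\cdot w,\qquad B=M[\nabla r]=\i[p^2,r].
\]

We use the Helffer--Sj\"ostrand calculus in the following standard form, cf.\
\cite[Appendix C]{DG}. Let $A=M[w]$, where $w=\vO(r^\sigma)$ with $\sigma<1$
and all derivatives of $w$ are bounded. Then $A$ is essentially self-adjoint on
$C_{\rm c}^\infty$, and $(A-z)^{-1}$ has order $0$ with bounds polynomial in
$|\Im z|^{-1}$. If $F$ is a symbol of order $0$ on $\R$, then
$F(A)=\vO(r^0)$ and
\[
[F(A),T]=\vL_F(\ad_AT),\qquad
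\vL_F(T):=-\int(A-z)^{-1}T(A-z)^{-1}\,\d\mu_F(z).
\]
Commuting resolvents shows that
\begin{equation}\label{eq:HS}
\begin{aligned}
&\vL_F(T)&&\text{has the order of }T,\\
&\vL_F(T)-F'(A)T&&\text{has the order of }\ad_AT,\\
&\vL_F(T)-f(A)Tf(A)&&\text{has the order of }\ad_A^2T,
\end{aligned}
\end{equation}
where in the last line $F'=f^2$ with $f\in C_{\rm c}^\infty$. The third
statement follows by comparing both terms with $\frac12(F'(A)T+TF'(A))$.

\begin{thm}[{\cite[Theorems 1.7, 1.8, Corollary 1.9]{AIIS}}]\label{thm:LAP}
Let $\lambda\notin\vT_{\rm p}(H)$. For non-real $z$ near $\lambda$ the resolvent
is uniformly bounded from $\vB$ to $\vB^*$, and $R(\lambda\pm\i0)$ exist in
$\vL(L^2_s,L^2_{-s})$ for $s>1/2$. There is $\beta>0$ such that for every small
$c_0>0$ the following holds. If $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on
$(-\infty,c_0]$ and $\chi=0$ on $[2c_0,\infty)$, then
\begin{equation}\label{eq:micro}
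\norm{\chi(B)R(\lambda+\i0)\psi}_{L^2_{-1/2+\beta}}
\le C\norm\psi_{L^2_{1/2+\beta}}.
\end{equation}
\end{thm}

By the equation, two derivatives of $R(\lambda+\i0)\psi$ are bounded in $\vB^*$
as well. In \cite{AIIS} the bound \eqref{eq:micro} is stated for
$\tilde B=M[\nabla\tilde r]$, where $\tilde r$ is a Graf function and
$\nabla(\tilde r-r)=\vO(r^{-1})$ with all derivatives. This makes no
difference. With $J=(1+p^2)^{-1}$, both $BJ-J\tilde B$ and $[\tilde B,J]$ have
order $-1$, and hence so has $(\chi(B)-\chi(\tilde B))J$.

\subsection{Effective potentials and $N$-body scattering theory}

For $a\in\vA_1$ let $I_a=\sum_{b\not\le a}V^b_{\rm lr}$. For $E>0$ and
$\omega\in\bS_a'$ define the phase
\begin{equation}\label{eq:phase}
K_a(s\omega,E)=\sqrt E\,s-\frac1{2\sqrt E}\int_1^sI_a(s'\omega)\,\d s'.
\end{equation}
The wave operators of \cite{Sk1} are built from a solution $\breve K_a$ of an
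eikonal equation. We only need to know that
$\partial_s(\breve K_a-K_a)(s\omega,E)=\vO(s^{-1-\epsilon})$ locally uniformly
in $\omega\in\bS_a'$, which follows from the eikonal equation because
$2\mu>1$. So $\breve K_a-K_a$ has a limit as $s\to\infty$. The Dollard
modification leads to the same notion of stationary completeness
\cite[Remarks 2.2]{Sk1}.

\begin{thm}[\cite{Sk1}, see also {\cite[Section 2.2]{Sk3}}]\label{thm:Sk}
Let $\lambda\in\vE$, $\lambda_\alpha:=\lambda-\lambda^\alpha>0$, $\psi\in\vB$
and $g\in L^2(\bS_a)$. The weakly continuous version of \eqref{eq:Gamma} is
given by
\begin{multline*}
\inp{\Gamma^\pm_\alpha(\lambda)\psi,g}=c_\alpha^\pm\lim_{L\to\infty}L^{-1}
\big\langle1_{\{|x|<L\}}R(\lambda\pm\i0)\psi,\\
u^\alpha\otimes|x_a|^{(1-d_a)/2}\e^{\pm\i\breve K_a(x_a,\lambda_\alpha)}
g(\pm\hat x_a)\big\rangle,
\end{multline*}
where $\hat x_a=x_a/|x_a|$ and $|c_\alpha^\pm|^2=\pi^{-1}\lambda_\alpha^{1/2}$.
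\end{thm}

We also use the one-body theory \cite{Is,GY}, see also \cite{Sk1}. Let $W$ be a
real symbol of order $-\mu$ on $\R^d$, and let $K$ be the phase
\eqref{eq:phase} formed with $W$. Then $p^2+W$ has no positive eigenvalues, and
for $E>0$ and $\psi\in L^2_\infty$ there is $g\in L^2(\mathbb S^{d-1})$ with
\begin{equation}\label{eq:onebody}
(p^2+W-E-\i0)^{-1}\psi-\theta(|x|)|x|^{(1-d)/2}\e^{\i K(x,E)}g(\hat x)
\in\vB_0^*.
\end{equation}

\section{Stationary complete energies for the $N$-body problem}

\begin{thm}\label{thm:A}
Under Condition \ref{cond} every $\lambda\in\vE$ is stationary complete.
\end{thm}

By complex conjugation it suffices to treat the upper sign in
\eqref{eq:Parseval}. Fix $\lambda\in\vE$. An $N$-body Hamiltonian on $\bX$, with
any family of collision planes, is called \emph{admissible} if it obeys
Condition \ref{cond} and $\lambda$ is neither a threshold nor an eigenvalue of
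it. In Subsections \ref{ss:inf}--\ref{ss:cones}, $H$ and $H'$ are arbitrary
admissible Hamiltonians, and $\chi$ is chosen so that \eqref{eq:micro} holds for
both. With a large constant $c$ we put
\[
P=P_H=(\lambda+c)(H+c)^{-1}.
\]
This operator maps $H^k_s$ to $H^{k+2}_s$ for $-2\le k\le0$.

\subsection{Outgoing solutions at infinity}\label{ss:inf}

Let $\lim_\omega$ denote the limit as $\varepsilon\to0_+$ along a fixed
ultrafilter. For bounded continuous $f$ and for $u,v\in\vB^*$ define
\[
\mean_Lf(L)=\lim_\omega\,\varepsilon\int_1^\infty f(L)L^{-1-\varepsilon}\d L,
\qquad(u,v)=\lim_\omega\,\varepsilon\inp{u,r^{-1-\varepsilon}v}.
\]
The mean $\mean$ is positive and extends $\lim_{L\to\infty}$. By Fubini's
theorem
\begin{equation}\label{eq:avg}
\mean_L\,L^{-1}\inp{u,\vartheta(r/L)v}=(u,v)\int\vartheta\,\d t,\qquad
\vartheta\in C_{\rm c}(0,\infty).
\end{equation}
If $L^{-1}\inp{1_{\{|x|<L\}}u,v}$ converges, its limit is $(u,v)$. The seminorm
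$\norm u_*=(u,u)^{1/2}$ is dominated by the norm of $\vB^*$ and vanishes on
$\vB_0^*$. Let $\vU$ be the Hilbert space obtained by separation and
completion.

Operators of order $0$ act boundedly on $\vU$, and operators of negative order
act as zero. If the commutators of $T$ with $r^{-1-\varepsilon}$ are uniformly
short-range, then $(u,Tv)=(T^*u,v)$.

We call $\Phi$ \emph{regular} if $\Phi$ and $\Phi^*$ have order $0$ from $L^2$
to $H^2$, and if for some $\epsilon>0$
\[
[B,\Phi]=\vO(r^{-\epsilon}),\qquad[\varphi,\Phi]=\vO(r^{t-\epsilon})
\]
for all symbols $\varphi$ of order $t$, uniformly on bounded sets of symbols.
Regular operators form a $*$-algebra. By \eqref{eq:HS} they commute with
$\chi(B)$ modulo negative order. The operator $P$ is regular, since
$[V_b,B]=[V_b,M[x^b/r]]$ has order $-1$ from $H^2$ to $H^{-2}$.

Let $\vD(H)=R(\lambda+\i0)L^2_\infty$. This space contains the compactly
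supported $H^2$-functions, so it is stable under multiplication by $\theta_L$.
Let $\vK(H)$ be the closure of its image in $\vU$. Compactly supported sources
give a dense subspace. On $\vK(H)$ we have $P=1$, so a first order differential
operator $T$ with bounded coefficients acts there as the bounded operator $TP$.

Suppose $v$ has two derivatives in $\vB^*$ and $\chi(B)v=0$ in $\vU$. Applying
the inequality $B-c_0\ge\chi(B)^2(B-c_0)$ to $r^{-(1+\varepsilon)/2}v$ gives
\begin{equation}\label{eq:pos}
(Bv,v)\ge c_0\norm v_*^2 .
\end{equation}
By \eqref{eq:micro} this applies to elements of $\vD(H)$ and $\vD(H')$, to their
images under regular operators, and to sums of these. In particular
\begin{equation}\label{eq:posG}
(Bv,G^*Gv)\ge c_0\norm{Gv}_*^2\quad\text{for }v\in\vK(H)\text{ and regular }G.
\end{equation}

\begin{lemma}\label{lem:Green}
Let $u=R(\lambda+\i0)g$ and $u'=R'(\lambda+\i0)g'$ with $g,g'\in L^2_\infty$,
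and let $\Phi$ be regular. Then
\begin{equation}\label{eq:Green}
\mean_L\inp{\eta_Lu',\i(H'\Phi-\Phi H)\eta_Lu}
=(Bu',\Phi u)+\i\inp{g',\Phi u}-\i\inp{u',\Phi g}.
\end{equation}
Moreover
\begin{equation}\label{eq:flux}
(Bu,u)=2\Im\inp{g,u}=2\pi\inp{g,\delta(H-\lambda)g}.
\end{equation}
Finally, if $G$ is a smooth bounded real function with
$\nabla G=\vO(r^{-1})$, then
\begin{equation}\label{eq:virial}
\Re(v,r\nabla G\cdot p\,v)=0\quad\text{for }v\in\vK(H).
\end{equation}
\end{lemma}

\begin{proof}
The expression under the mean in \eqref{eq:Green} is
\[
\i\inp{(H'-\lambda)\eta_Lu',\Phi\eta_Lu}
-\i\inp{\Phi^*\eta_Lu',(H-\lambda)\eta_Lu}.
\]
Here $(H-\lambda)\eta_Lu=\eta_Lg+\i L^{-1}\theta'(r/L)Bu$, up to a term of norm
$\vO(L^{-3/2})$ supported in $L\le r\le2L$, and similarly for $u'$. The sources
give the last two terms of \eqref{eq:Green}. In the other terms we move $\eta_L$
through $\Phi$ and $\Phi^*$ at the cost $\vO(L^{-\epsilon})$. By
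\eqref{eq:avg} and $\int\theta'(1-\theta)=1/2$, each of them contributes
$\frac12(Bu',\Phi u)$. The same computation with $\Phi=1$ and $u'=u$ gives
\eqref{eq:flux}.

If $g$ has compact support and $\vartheta\in C^\infty_{\rm c}(0,\infty)$ is
real, then $\Re\inp{u,\nabla(\vartheta(r/L)G)\cdot pu}=0$ for large $L$, by
conservation of current. Take the mean. The term with $\vartheta'$ drops out
since $\int\vartheta'=0$, and \eqref{eq:virial} remains.
\end{proof}

\subsection{Increasing observables}

For small $\epsilon>0$ let
\[
E(v)=\norm{r^{-1/2-\epsilon}v}^2+\norm{r^{-1/2}\chi(B)v}^2 .
\]
A regular self-adjoint operator $\Psi$ is \emph{increasing} for $H$ if, for some
$C$ and $\epsilon$,
\[
q_\Psi(v):=\inp{v,\i[H,\Psi]v}+CE(v)\ge E(v)
\]
for all compactly supported $v\in H^2$. We may always decrease $\epsilon$ and
increase $C$, so short-range operators are dominated by $q_\Psi$.

The commutator of $\chi(B)$ with $\eta_L\theta_\rho$ is
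$\rho^{-1/2}\vO(r^{-1/2})$, uniformly in $L$. Hence
\begin{equation}\label{eq:Ebound}
E(\eta_L\theta_\rho v)\le C\rho^{-2\epsilon}\norm v_{\vB^*}^2
+C\rho^{-2\beta}\norm{\chi(B)v}_{L^2_{-1/2+\beta}}^2 .
\end{equation}

Let $u=R(\lambda+\i0)\psi$ with $\psi\in L^2$ of compact support. For large
$\rho$ put
\[
u_\rho=\theta_\rho u,\qquad g_\rho=(H-\lambda)u_\rho=[p^2,\theta_\rho]u,\qquad
j_\rho(\Psi)=2\Im\inp{g_\rho,\Psi u_\rho}.
\]
The function $g_\rho$ is supported in $\rho\le r\le2\rho$ and has norm
$\vO(\rho^{-1/2})$. As in the proof of Lemma \ref{lem:Green},
\begin{equation}\label{eq:jmean}
\mean_\rho\,j_\rho(\Psi)=(Bu,\Psi u)\quad\text{for regular }\Psi=\Psi^*.
\end{equation}
If $\Psi$ is increasing, then \eqref{eq:Green}, \eqref{eq:Ebound} and
\eqref{eq:micro} give
\begin{equation}\label{eq:Q}
0\le\mean_L\,q_\Psi(\eta_Lu_\rho)\le Q_\rho:=(Bu,\Psi u)-j_\rho(\Psi)
+C\rho^{-\epsilon},
\end{equation}
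and $\mean_\rho Q_\rho=0$ by \eqref{eq:jmean}.

\begin{lemma}\label{lem:Fatou}
Let $\Psi_n$ be increasing for $H$, with constants $C,\epsilon$ and order zero
bounds independent of $n$. If $\Psi_n$ converges strongly to a regular operator
$\Psi$, then
\[
\liminf_{n\to\infty}(Bv,\Psi_nv)\ge(Bv,\Psi v)\quad\text{for }v\in\vK(H).
\]
\end{lemma}

\begin{proof}
By density we can take $v=u$ as above. For fixed $\rho$ we have
$\Psi_ng_\rho\to\Psi g_\rho$ in $L^2_1$, and so
$j_\rho(\Psi_n)\to j_\rho(\Psi)$. By \eqref{eq:Q} the lower limit is at least
$j_\rho(\Psi)-C\rho^{-\epsilon}$. Now take the mean in $\rho$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\Psi$ and $\Psi'$ be increasing for $H$ and $H'$, respectively. Let $\Phi$
be regular, and suppose that for compactly supported $v,v'\in H^2$
\begin{equation}\label{eq:dom}
|\inp{v',(H'\Phi-\Phi H)v}|^2\le C\,q_{\Psi'}(v')\,q_\Psi(v).
\end{equation}
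Then $\Phi\vK(H)\subseteq\vK(H')$. In particular an increasing operator leaves
$\vK(H)$ invariant.
\end{lemma}

\begin{proof}
With $u$ as above, we approximate $\Phi u$ by
\[
w=\theta_{\rho/2}R'(\lambda+\i0)\Phi g_\rho\in\vD(H').
\]
Put $g'=(H'-\lambda)w$. We have $\norm{\Phi g_\rho}_\vB\le C$ and
$\norm{\Phi g_\rho}_{L^2_{1/2+\beta}}\le C\rho^\beta$. So $g'$ is bounded in
$\vB$, $w$ and its first two derivatives are bounded in $\vB^*$, and
$E(\eta_Lw)\le C$ by \eqref{eq:Ebound} and \eqref{eq:micro}, all uniformly in
$\rho$. Then \eqref{eq:Green} shows that $\mean_Lq_{\Psi'}(\eta_Lw)\le C$. By
\eqref{eq:Green}, \eqref{eq:dom}, \eqref{eq:Q} and the Cauchy--Schwarz
inequality for $\mean$,
\begin{equation}\label{eq:cross}
(Bw,\Phi u)+\i\inp{g',\Phi u_\rho}-\i\inp{w,\Phi g_\rho}=\vO(Q_\rho^{1/2}).
\end{equation}

The functions $g_\rho$ and $u_\rho$ are supported where $\theta_{\rho/2}=1$, and
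$\Phi$ commutes with the cut-offs modulo $\vO(r^{-\epsilon})$. Together with
\eqref{eq:flux} this gives
\begin{align*}
\inp{g',\Phi u_\rho}&=\inp{\Phi g_\rho,\Phi u_\rho}+\vO(\rho^{-\epsilon}),\\
(Bw,w)&=2\Im\inp{\Phi g_\rho,w}+\vO(\rho^{-\epsilon}).
\end{align*}
Twice the real part of \eqref{eq:cross} therefore reads
\[
2\Re(Bw,\Phi u)=j_\rho(\Phi^*\Phi)+(Bw,w)+\vO(Q_\rho^{1/2}+\rho^{-\epsilon}).
\]
Applying \eqref{eq:pos} to $\Phi u-w$ we obtain
\[
c_0\dist(\Phi u,\vK(H'))^2\le(Bu,\Phi^*\Phi u)-j_\rho(\Phi^*\Phi)
+C(Q_\rho^{1/2}+\rho^{-\epsilon}).
\]
The left side does not depend on $\rho$. The right side has mean zero, by
\eqref{eq:jmean} and $\mean\,Q_\rho^{1/2}\le(\mean\,Q_\rho)^{1/2}=0$.

For the last assertion take $H'=H$ and $\Phi=\Psi=\Psi'$. Then \eqref{eq:dom}
follows from the Cauchy--Schwarz inequality for the forms $q_\Psi$ and $E$.
\end{proof}

\subsection{Yafaev's functions and localization in cones}\label{ss:cones}

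A smooth homogeneous function on $\bX\setminus\{0\}$ is \emph{adapted} to a
family of collision planes if, for each plane $\bX_b$, it depends only on $x_b$
in a conic neighbourhood of $\bX_b\setminus\{0\}$. We quote the construction of
\cite{Ya1} in the form of \cite[Section 3]{Sk2}; see also
\cite[Lemmas 3.2 and 3.3]{Sk3}.

\begin{lemma}\label{lem:Yafaev}
For each small $\varkappa>0$ there are adapted functions $m_a\ge0$,
$a\in\vA_1$, homogeneous of degree $1$, with the following properties.
\begin{enumerate}[1)]
\item $m_a$ vanishes near $\bX_b\setminus\{0\}$ for $b\not\le a$, and it is
supported where $|x^a|\le C\sqrt\varkappa\,|x|$.
\item $m=\sum m_a$ is convex, and $|\nabla m-\hat x|\le C\sqrt\varkappa$.
\item If $x_0\in\bX_a'$ and $\varkappa$ is small enough, depending on $x_0$,
then $m$ is a positive multiple of $|x_a|$ near $x_0$.
\end{enumerate}
\end{lemma}

The functions $\zeta_a=m_a/m$ form an adapted partition of unity. Homogeneous
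functions are tacitly multiplied by $\theta(|x|)$ when they are differentiated.

\begin{proposition}\label{prop:cone}
Let $\zeta$ be real, homogeneous of degree $0$, and adapted to a family which
contains the collision planes of both $H$ and $H'$. If $1_{\supp\zeta}(H'-H)$ is
short-range from $H^2$ to $L^2$, then $\zeta\vK(H)\subseteq\vK(H')$.
\end{proposition}

\begin{proof}
Let $\varphi$ be adapted and of degree $1$, and put
$M_\varphi=M[\nabla\varphi]$. We have
$[V_b,M_\varphi]=[V_b,M[\pi^b\nabla\varphi]]$, and $\inp{x^b}\ge c'r$ on the
support of $\pi^b\nabla\varphi$. So these commutators are short-range from $H^2$
to $H^{-2}$, and
\begin{equation}\label{eq:hess}
P'\,\i(H'M_\varphi-M_\varphi H)P\equiv4P'\,(p\cdot\varphi''p)\,P
\end{equation}
if either $H'=H$ or $\supp\varphi\subseteq\supp\zeta$.

Near a point of $\bX_b'$ the Hessian $\varphi''$ annihilates $\bX^b+\R x_b$, and
$\nabla\zeta$ is orthogonal to this space. The Hessian of $|x_b|$ is positive
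definite on its orthogonal complement. By Lemma \ref{lem:Yafaev} and
compactness of the sphere, a finite sum $\tilde m$ of convex adapted functions
satisfies
\[
\pm\varphi''\le\tilde m'',\qquad r\,\nabla\zeta\otimes\nabla\zeta\le\tilde m''
\qquad\text{for }|x|\ge2 .
\]
By \eqref{eq:hess}, $\Psi=PM_{\tilde m}P$ and $\Psi'=P'M_{\tilde m}P'$ are
increasing, and \eqref{eq:dom} holds for $\Phi=P'M_\varphi P$. Also
$P'M_\varphi-M_\varphi P=\vO(r^{-1})$, so $\Phi$ acts on $\vK(H)$ as
$M_\varphi$. Thus, in both cases,
\begin{equation}\label{eq:Mphi}
M_\varphi\vK(H)\subseteq\vK(H').
\end{equation}
Furthermore $q_\Psi(v)\ge\norm{r^{1/2}\nabla\zeta\cdot pPv}^2$. So
\eqref{eq:Q} and Fatou's lemma give $r^{1/2}\nabla\zeta\cdot pPu\in L^2$ for the
functions $u$ considered there. Hence $r\nabla\zeta\cdot p=0$ on $\vK(H)$.

Now take $m$ from Lemma \ref{lem:Yafaev} with $\varkappa$ small. By
\eqref{eq:Mphi} with $H'=H$, the operator $M_m$ maps $\vK(H)$ to itself. It is
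close to $B$, so by \eqref{eq:pos} it is coercive and therefore surjective.
Since $M_{\zeta m}=\zeta M_m+2m\nabla\zeta\cdot p+\vO(r^{-1})$, we conclude that
\[
\zeta\vK(H)=\zeta M_m\vK(H)=M_{\zeta m}\vK(H)\subseteq\vK(H').\qedhere
\]
\end{proof}

\subsection{Solutions carried by a collision plane}\label{ss:plane}

Fix $a\in\vA_1\setminus\{a_{\min}\}$. We consider admissible Hamiltonians
$H_a+W$, where $W$ is a real symbol of order $-\mu$. Their collision planes are
$\{0\}$ and the $\bX_b$ with $b\le a$.

Let $Z$ be the orthogonal projection in $\vU$ onto the kernel of multiplication
by $|x^a|/r$. For this family of planes the function $\zeta_a$ equals $1$ near
$\bX_a$, and its support shrinks to $\bX_a$ as $\varkappa\to0$. So
$\zeta_a\to Z$ strongly, and by Proposition \ref{prop:cone} the space
$\vK(H_a+W)$ is invariant under $Z$.

\begin{proposition}\label{prop:plane}
Let $H_j=H_a+W_j$, $j=1,2$, be as above, and suppose that $W_1-W_2$ decays
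rapidly along $\bX_a$. Then $Z\vK(H_1)\subseteq\vK(H_2)$.
\end{proposition}

This is the step which needs $\mu>\sqrt3-1$. Choose exponents with
\begin{equation}\label{eq:exp}
\delta=\sqrt3-1<1-\sigma<\delta'<\mu,\qquad\gamma=\delta-\sigma .
\end{equation}
We use a convex function of Graf--Derezi\'nski type \cite{Gr,De}.

\begin{lemma}\label{lem:Graf}
There is a smooth convex function $\varrho$ on $\bX^a$ such that
$|z|\le\varrho(z)\le|z|+C$ and $\pi^b\nabla\varrho(z)=0$ for $|z^b|<1/2$,
$b\le a$. Its derivatives and $\varrho_*=\varrho-z\cdot\nabla\varrho$ are
bounded.
\end{lemma}

\begin{proof}
Let $\nu_b=C_1^{\dim\bX^b}$ and
$\varrho_0(z)=\max_{b\le a}(|z|^2-|z^b|^2+\nu_b)^{1/2}$, a maximum of convex
functions. Suppose $|z^b|\le1$ and the maximum is attained at $e$ with
$b\not\le e$. Comparison with $a_{\min}$ gives $|z^e|^2\le\nu_e-1$. Let
$\bX^{e'}=\bX^e+\bX^b$. Then $|z^{e'}|^2\le C_0\nu_e$ with $C_0$ independent of
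$C_1$, and $\nu_{e'}\ge C_1\nu_e$. For $C_1>C_0+1$ the index $e'$ gives a larger
value, a contradiction. So $\varrho_0$ is independent of $z^b$ for $|z^b|\le1$.

Let $\varrho$ be the convolution of $\varrho_0$ with an even mollifier of radius
$1/2$. Convexity gives $2\varrho(z)-\varrho(2z)\le\varrho_*(z)\le\varrho(0)$.
The other properties are clear.
\end{proof}

For $1\le n\le\infty$ and $\kappa\ge1$ define
\begin{gather*}
\ell=r^\delta\varrho(x^a/r^\delta),\qquad t_n=(r^{-1}+n^{-1})^{-\sigma},\qquad
A_n=M[t_n\nabla\ell],\\
h_\kappa=\theta\big(\ell/(\kappa r^{\delta'})\big).
\end{gather*}
For the rest of this subsection $P=P_{H_a}$. Since $P-P_{H_j}=\vO(r^{-\mu})$, we
still have $P=1$ on $\vK(H_j)$. Put
\[
\Psi_n=P^2\theta(A_n)^2P^2,\qquad
\Psi'_\kappa=-P^2h_\kappa\bar\theta(A_\infty)^2h_\kappa P^2 .
\]
The next lemma is proved in Appendix \ref{app:comm}.

\begin{lemma}\label{lem:mono}
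\begin{enumerate}[1)]
\item For fixed $n$ and $\kappa$, the operators $P$, $h_\kappa$ and $F(A_n)$,
with $F$ a symbol of order $0$, commute modulo $\vO(r^{-\gamma})$, and
$[A_n,P]=\vO(r^{-\gamma})$. If $G$ is a product of such factors, then $PGP$ is
regular and $[W_j,PGP]\equiv0$.
\item $\Psi_n$ and $\Psi'_\kappa$ are increasing for $H_1$ and $H_2$, uniformly
in $n$ and $\kappa$.
\item For $n<\infty$ the operator $PA_nP$ is increasing for $H_1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
{\bf I} (the cluster has zero velocity). Let $n<\infty$. By Lemmas
\ref{lem:mono} and \ref{lem:transfer}, $A_n$ is a bounded self-adjoint operator
on $\vK(H_1)$. It commutes with the symbol $|x^a|^2/r^2$, so it preserves
$Z\vK(H_1)$. For $v$ in this space $(\ell/r)v=0$, and \eqref{eq:virial} with
$G=\ell/r$ gives
\[
(v,A_nv)=2n^\sigma\Re(v,\nabla\ell\cdot p\,v)=0 .
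\]
Hence $A_n=0$ on $Z\vK(H_1)$. Since $\theta(t)/t$ is a symbol, also
$\theta(A_n)=0$ there.

{\bf II} (the cluster is small). Fix $v\in Z\vK(H_1)$. We have $A_n\to A_\infty$
on the common core $C_{\rm c}^\infty$, so $\Psi_n\to\Psi_\infty$ strongly. By
Step I and Lemma \ref{lem:Fatou}, $(Bv,\Psi_\infty v)\le0$. By \eqref{eq:posG}
with $G=P\theta(A_\infty)P$ this means that $\Psi_\infty v=0$.

Likewise $\Psi'_\kappa\to0$ strongly as $\kappa\to\infty$. Lemma \ref{lem:Fatou}
and \eqref{eq:posG} with $G=P\bar\theta(A_\infty)h_\kappa P$ show that
$\Psi'_\kappa v\to0$ in $\vU$. Therefore
\begin{equation}\label{eq:approx}
\Phi_\kappa v\to v,\qquad\text{where }
\Phi_\kappa=P^4-\Psi_\infty+\Psi_\kappa'.
\end{equation}

{\bf III} (changing the potential). By Lemma \ref{lem:mono},
\[
\Phi_\kappa=(1-h_\kappa^2)P^2\bar\theta(A_\infty)^2P^2+\vO(r^{-\gamma}).
\]
We have $|W_1-W_2|\le C\inp{x^a}r^{-1-\mu}$, and $|x^a|\le2\kappa r^{\delta'}$
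on the support of $1-h_\kappa^2$. Since $\delta'<\mu$ and $\gamma+\mu>1$, the
operator $(W_1-W_2)\Phi_\kappa$ is short-range. Thus
\[
H_2\Phi_\kappa-\Phi_\kappa H_1\equiv[H_a,\Psi'_\kappa]-[H_a,\Psi_\infty].
\]
The Cauchy--Schwarz inequality for $q_{\Psi_\infty}$, $q_{\Psi'_\kappa}$ and $E$
now gives \eqref{eq:dom} with $\Psi=\Psi'=\Psi_\infty+\Psi'_\kappa$. So
$\Phi_\kappa v\in\vK(H_2)$ by Lemma \ref{lem:transfer}, and \eqref{eq:approx}
completes the proof.
\end{proof}

\subsection{Channel subspaces and a separable Hamiltonian}

For a channel $\alpha=(a,\lambda^\alpha,u^\alpha)$ with $\lambda_\alpha>0$ and
for $g\in L^2(\bS_a)$ let
\[
v_\alpha[g]=u^\alpha\otimes\theta(|x_a|)|x_a|^{(1-d_a)/2}
\e^{\i K_a(x_a,\lambda_\alpha)}g(\hat x_a).
\]
For $\varphi\in L^2(\bX^a)$ and $f\in\vB^*(\bX_a)$ we have
$\norm{\varphi\otimes f}_{\vB^*}\le\norm\varphi\norm f_{\vB^*}$. Approximating
$\varphi$ by compactly supported functions, we see that $|x^a|/r$ annihilates
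$\varphi\otimes f$ in $\vU$. From this we read off:
\begin{enumerate}[a)]
\item $\norm{v_\alpha[g]}_*=\norm g$, so these functions form a closed subspace
$\vC_\alpha\subseteq\vU$.
\item $\zeta v_\alpha[g]=v_\alpha[\zeta g]$ in $\vU$ if $\zeta$ is continuous
and homogeneous of degree $0$.
\item The spaces $\vC_\alpha$ are mutually orthogonal. For different $a$ this
follows from b), since the sets $\bS_a'$ are disjoint and of full measure.
\item $Bv_\alpha[g]=2\lambda_\alpha^{1/2}v_\alpha[g]$ in $\vU$ for
$g\in C_{\rm c}^\infty(\bS'_a)$.
\end{enumerate}
The space $\vC_\alpha$ is unchanged if we add to $K_a$ a real function which
converges along rays, such as $\breve K_a-K_a$. We put
$\vC(H)=\bigoplus_\alpha\vC_\alpha$.

Let $d=\dist(\lambda,\vT(H))$, where $H$ is now the Hamiltonian of Theorem
\ref{thm:A}, and let $a$ and $W$ be as in Subsection \ref{ss:plane}. Choose
$L_0$ so large that $W_0(x_a)=\theta(|x_a|/L_0)W(x_a)$ satisfies $|W_0|<d/4$,
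and put
\[
h=p_a^2+W_0,\qquad H_3=H^a\otimes1+1\otimes h .
\]
This is an $N$-body Hamiltonian with the collision planes $\bX_b$ and
$\bX_b\cap\bX^a$, $b\le a$. Its thresholds and eigenvalues lie in
$\vT(H)+[-d/4,0]$, so it is admissible.

\begin{lemma}\label{lem:sep}
$Z\vK(H_3)\subseteq\vC(H_a+W)$.
\end{lemma}

\begin{proof}
By density we consider $R_3(\lambda+\i0)(\varphi\otimes\psi_0)$ with
$\varphi\in C^\infty_{\rm c}(\bX^a)$ and $\psi_0\in C_{\rm c}^\infty(\bX_a)$.
Write $U\varphi'$ for the limit of
$R_3(\lambda+\i\varepsilon)(\varphi'\otimes\psi_0)$, when it exists.

Let $f\in C_{\rm c}^\infty(\R\setminus\vT_{\rm p}(H^a))$. Then
$f(H^a)\varphi\in L^2_\infty$. By Theorem \ref{thm:LAP} for $H^a$, the functions
$(H^a-z)^{-1}f(H^a)\varphi$ are bounded in $\vB^*(\bX^a)$, uniformly in all
non-real $z$. Diagonalizing $h$ we get
$\norm{1_{\{|x^a|<L\}}Uf(H^a)\varphi}^2\le CL$ for $L\ge1$. This implies
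$\norm{1_{\{|x^a|<\varkappa r\}}Uf(H^a)\varphi}_*^2\le C\varkappa$, and so
\begin{equation}\label{eq:cont}
ZUf(H^a)\varphi=0 .
\end{equation}

Take a smooth partition $f_-+f_0+f_+=1$ subordinate to
$(-\infty,\lambda-d/2)$, $(\lambda-d,\lambda+d)$ and $(\lambda+d/2,\infty)$.
Since $\vT_{\rm p}(H^a)\subseteq\vT(H)$, \eqref{eq:cont} applies to $f_0$. On
the range of $f_+(H^a)$ we have $H_3-\lambda\ge d/4$, so
$Uf_+(H^a)\varphi\in L^2$.

On the spectral subspace $H^a\le\lambda-d/2$ we diagonalize $H^a$ and use
Theorem \ref{thm:LAP} for $h$. This shows that $U$ is defined there and that
$\norm{U\varphi'}_{\vB^*}\le C\norm{\varphi'}$. By \eqref{eq:cont} and
continuity, $ZU$ annihilates the spectral component of $f_-(H^a)\varphi$ outside
$\vT_{\rm p}(H^a)$. As $\vT_{\rm p}(H^a)$ is countable, the remaining component
is a convergent sum of eigenvectors $u^\alpha$. Finally
$Uu^\alpha=u^\alpha\otimes(h-\lambda_\alpha-\i0)^{-1}\psi_0$ belongs to
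$\vC_\alpha$ by \eqref{eq:onebody}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:A}}

We start with a remark on admissibility. If $H'$ is self-adjoint, then $\lambda$
is an eigenvalue of $H'+t\e^{-|x|^2}$ for at most countably many real $t$,
because eigenfunctions for different $t$ are orthogonal in
$L^2(\e^{-|x|^2}\d x)$. The thresholds of $H_b+W$, $b\in\vA_1$, belong to
$\vT(H)$. So $H_b+W$ can be made admissible by adding a Gaussian to $W$.

We prove by induction over $a\in\vA_1$ that
\begin{equation}\label{eq:ind}
\vK(H_a+W)\subseteq\vC(H_a+W)
\end{equation}
whenever $W$ is a real symbol of order $-\mu$ and $H_a+W$ is admissible. For
$a=a_{\min}$ this is \eqref{eq:onebody}; if $\lambda<0$, the left side is zero.

{\bf I} (one cone). Let $\tilde H$ be $H$ or some $H_a+W$, let $\zeta_b$ belong
to its partition of unity, and suppose \eqref{eq:ind} is known for $b$. Choose a
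smooth $\tilde\zeta$, homogeneous of degree $0$, which equals $1$ near
$\supp\zeta_b$ and vanishes near the planes $\bX_e$ of $\tilde H$ with
$e\not\le b$. Let
\[
H'=H_b+\theta(|x|)\tilde\zeta I_b+t\e^{-|x|^2},
\]
where $I_b$ is formed with $\tilde H$ and $t$ makes $H'$ admissible. By
Proposition \ref{prop:cone},
$\zeta_b\vK(\tilde H)\subseteq\vK(H')\subseteq\vC(H')$. By b), the channel
amplitudes $g$ of a vector $\zeta_bv$ vanish outside $\supp\zeta_b$. On this set
the phases \eqref{eq:phase} of $H'$ and $\tilde H$ differ by a function which
converges along rays. Hence
\begin{equation}\label{eq:onecone}
\zeta_b\vK(\tilde H)\subseteq\vC(\tilde H).
\end{equation}

{\bf II} (the induction step). Let $H_1=H_a+W$, and assume \eqref{eq:ind} for
all $b\lneq a$. Since $1-\zeta_a=\sum_{b\lneq a}\zeta_b$, letting
$\varkappa\to0$ in \eqref{eq:onecone} gives $(1-Z)\vK(H_1)\subseteq\vC(H_1)$.

Next let $\tilde\zeta$ equal $1$ near $\bX_a$ and vanish near $\bX^a$, and take
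an admissible
\[
H_2=H_a+\theta(|x|)\tilde\zeta\,W_0(x_a)+t\e^{-|x|^2}.
\]
By Proposition \ref{prop:plane}, $Z\vK(H_1)\subseteq\vK(H_2)$. For small
$\varkappa$ the function $\zeta_a$ vanishes near $\bX^a$, so it is adapted to
the planes of $H_3$, and $H_2-H_3$ decays rapidly on its support. Proposition
\ref{prop:cone} and the limit $\varkappa\to0$ give
$Z\vK(H_2)\subseteq\vK(H_3)$. By Lemma \ref{lem:sep},
$Z\vK(H_1)\subseteq\vC(H_1)$. This proves \eqref{eq:ind}.

{\bf III} (the Parseval formula). Summing \eqref{eq:onecone} over $b\in\vA_1$
with $\tilde H=H$, we obtain $\vK(H)\subseteq\vC(H)$. Let $\psi\in L^2_\infty$
and $u=R(\lambda+\i0)\psi$, and let $\Pi_\alpha$ be the projection onto
$\vC_\alpha$. By Theorem \ref{thm:Sk} and a),
\[
\norm{\Gamma^+_\alpha(\lambda)\psi}^2
=\pi^{-1}\lambda_\alpha^{1/2}\norm{\Pi_\alpha u}_*^2 .
\]
Since $u=\sum\Pi_\alpha u$, it follows from \eqref{eq:flux} and d) that
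\[
2\pi\inp{\psi,\delta(H-\lambda)\psi}=(Bu,u)
=\sum_\alpha2\lambda_\alpha^{1/2}\norm{\Pi_\alpha u}_*^2
=2\pi\sum_\alpha\norm{\Gamma_\alpha^+(\lambda)\psi}^2 .
\]
Theorem \ref{thm:A} is proved.\qed

\section{A new channel below the critical exponent}

In this section and in Appendix \ref{app:ode}, $\mu$ denotes the number
$\sqrt3-1$, so that
\begin{equation}\label{eq:crit}
\mu(1+\mu/2)=1,
\end{equation}
and $x,y$ are real variables. Let particles $2$ and $3$ not interact. In Jacobi
coordinates the Hamiltonian of three particles on a line is
\begin{equation}\label{eq:H3}
H=p_x^2+p_y^2+V(x)+U(y+cx)\quad\text{on }L^2(\R^2),
\end{equation}
where $c>0$ depends on the masses.

\begin{thm}\label{thm:B}
Let $c>0$, and let $\Lambda:[0,\infty)\to[1,\infty)$ be non-decreasing and
unbounded. There are smooth real functions $V$ and $U$ with
\begin{equation}\label{eq:UV}
|V^{(k)}(x)|\le C_k\inp x^{-\mu-k},\qquad
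|U^{(k)}(y)|\le C_k\Lambda(|y|)\inp y^{-\mu-k}\qquad(k\ge0)
\end{equation}
such that the channel wave operators of \eqref{eq:H3} exist, and such that there
is an isometry $\Omega:L^2(\R_+,\d\xi)\to L^2(\R^2)$ with
$\e^{\i tH}\Omega=\Omega\e^{\i t\xi^2}$ whose range is orthogonal to the ranges
of all $W^+_\alpha$.
\end{thm}

Making $\Lambda$ smaller, we can assume that it grows at most logarithmically.
We identify $L^2(\R_+,\d\xi)$ with the functions of $y$ of positive momentum.

Here is the idea. A zero-energy bound state of the pair is weakly coupled,
through a long barrier, to a well of size $R$ and depth $R^{-\mu}$. The levels
of this well are spaced by $1/T$, where $T=R^{1+\mu/2}$. At time $T$ the third
particle exerts a force of size $T^{-1-\mu}$, which shifts these levels by
$RT^{-1-\mu}$. By \eqref{eq:crit} the shift is comparable to the spacing. With
the extra factor $\Lambda$, the third particle can therefore move the pair into
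the well adiabatically. Then we repeat the step.

\subsection{A bound state coupled to a distant well}

Let $v(x)=\inp x^{-\mu}$. A \emph{bound pair} $(V,\varphi)$ consists of a smooth
real $V$ with $V=v$ for large $|x|$, and a real normalized $\varphi\in L^2(\R)$
with $(p^2+V)\varphi=0$. By the Liouville--Green approximation
\cite[Chapter 6]{Ol}, $|\varphi'/\varphi|\sim v^{1/2}$ at infinity, so $\varphi$
and $\varphi'$ decay rapidly.

Fix a smooth non-increasing function $\mathsf s$, equal to $1$ on
$(-\infty,1/2]$ and to $-1$ on $[2,\infty)$, with $\mathsf s(1)=0$ and
$\mathsf s'(1)<0$. For large $L$ put $\eta=\max\{1/L,1/\Lambda(L)\}$. The symbol
$\asymp$ denotes two-sided bounds with absolute constants, for large $L$. The
following lemma is proved in Appendix \ref{app:ode}.

\begin{lemma}\label{lem:well}
Let $(V,\varphi)$ be a bound pair, let $x_*>0$ be such that $V=v$ on
$[x_*,\infty)$, and let $K\ge1$. For all large $L$ there are $\Delta,R>0$ and a
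smooth real $V_L$ with the following properties.
\begin{enumerate}[1)]
\item $\Delta=\vO(L^{-\infty})$ and $\Delta R^{1+\mu/2}\asymp K^2\eta$.
\item $V_L=V$ on $(-\infty,x_*]$. On $[x_*,x_*+1]$, $V_L-v=\vO(L^{-\infty})$
with all derivatives. On $[x_*+1,\infty)$,
$V_L=v(x)\mathsf s(x/L)\mathsf s(x/R)$.
\item There are a real normalized function $e$ supported in $[L,R]$, a number
$N\asymp K$ and real $\Phi_0,\Phi_1,\Phi_2\in H^2(\R)$ such that
$\bar x:=\inp{e,(x/R)e}\asymp1$ and, with $h_L=p^2+V_L$,
\begin{align*}
h_L\Phi_0&=0,&\Phi_0&=\varphi+Ne+o(1),\\
h_L\Phi_1&=\Delta\big(\varphi-e/N+o(1)\big),&\Phi_1&=\varphi+o(1),\\
h_L\Phi_2&=\Delta(x/R-\bar x)e,&\Phi_2&=o(1)
\end{align*}
as $L\to\infty$. The error on the left is in $L^2$, and those on the right are
in the norm $\norm{\inp{x/R}^2\cdot}$.
\item $\Phi_0=\varphi$ on $(-\infty,x_*]$, and the norms
$\norm{\inp x^2\Phi_j}_{L^2(\R_-)}$ are bounded in $L$.
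\end{enumerate}
\end{lemma}

With $\varphi_L=\Phi_0/\norm{\Phi_0}$ we get a new bound pair
$(V_L,\varphi_L)$. By 1),
\begin{equation}\label{eq:scales}
\Delta R\to0,\qquad\Delta R^2\to\infty .
\end{equation}

\subsection{Transport by the third particle}

Let $H$ be given by \eqref{eq:H3}, where $(V,\varphi)$ is a bound pair and
$U\in C^\infty_{\rm c}(\R_+)$ is real. We write $p=p_y$. If $\hat g$ is
supported in a compact interval $I\subset\R_+$ and $\xi_0=\min I$, then by
non-stationary phase
\begin{equation}\label{eq:nsp}
\norm{1_{\{y\le\xi_0t\}}\e^{-\i tp^2}g}\le Ct^{-2}\norm{\inp y^2g},\qquad t\ge1.
\end{equation}
So Cook's method gives an isometry
$\Omega_H=\slim_{t\to\infty}\e^{\i tH}(\varphi\otimes\e^{-\i tp^2}(\cdot))$ on
$L^2(\R_+,\d\xi)$.

\begin{lemma}\label{lem:step}
Let $x_*$, $K$ and $I$ be as above, and let $\epsilon>0$. There is a real
$\tilde U\in C_{\rm c}^\infty(\R_+)$ with the following property. Put
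$U_L(y)=R^{-1}\tilde U(\Delta y)$, and let $H_L$ be given by \eqref{eq:H3} with
$V_L$ and $U+U_L$. Then there are real numbers $b_L$ such that
\[
\limsup_{L\to\infty}\norm{\Omega_{H_L}\e^{\i b_L/p}f-\Omega_Hf}
\le\epsilon\norm f\quad\text{whenever }\hat f\in C^\infty_{\rm c}(I).
\]
\end{lemma}

\begin{proof}
{\bf I} (a two-level system). With $u=c\tilde U'$ and $\xi\in I$, let
$a=(a_0,a_1)$ solve
\[
\i\partial_sa=\mathsf h(u(2\xi s))a,\quad a(0)=(1,0),\qquad
\mathsf h(u)=\begin{pmatrix}1&-1/N\\-1/N&N^{-2}+\bar xu\end{pmatrix}.
\]
The parameters $N$ and $\bar x$ range over a compact set determined by $K$, and
all choices below are uniform on this set and on $I$.

The lower eigenvalue of $\mathsf h(u)$ is simple. For $u=0$ it is $0$, with
eigenvector $\mathsf v=(1,N)/\sqrt{1+N^2}$. As $u\to\infty$ the eigenvector
tends to $(1,0)$. We choose a large $u_0$, then a large $S$ and a small
$s_0>0$, and require that $u(s)=u_0(1-\theta(s/S))$ for $s\ge s_0$. We extend
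$\tilde U(s)=-c^{-1}\int_s^\infty u$ from $[s_0,\infty)$ to a function which
vanishes near $0$.

Whatever $u$ is on $[0,s_0]$, we have $\partial_s|a_1|\le1/N$ and
$|\partial_sa_0|\le1+1/N$. So $a$ is still close to $(1,0)$ when $2\xi s=s_0$.
Fix $s_1$ with $\xi_0s_1\ge4S$. By the adiabatic theorem \cite{Ka}, the choices
can be made so that
\begin{equation}\label{eq:adia}
|a(s_1)-\e^{\i b/\xi}\mathsf v|\le\epsilon .
\end{equation}
Here $b/\xi$ is the dynamical phase, and $b$ is bounded in $L$.

{\bf II} (an approximate solution). Let
\[
c_0=a_1/N,\qquad c_1=a_0-a_1/N,\qquad c_2=-u(2\xi s)a_1 .
\]
These functions of $(s,\xi)\in[0,s_1]\times I$ and their derivatives are bounded
in $L$. By Lemma \ref{lem:well}, $\psi=\sum_jc_j\Phi_j$ equals
$a_0\varphi+a_1e+o(1)$, also after differentiation in $s$ or multiplication by
$x/R$. Moreover $(x/R)\varphi=o(1)$. Hence
\begin{align}\label{eq:res}
\big(\Delta^{-1}h_L&+u(2\xi s)x/R-\i\partial_s\big)\psi\\
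&=(c_1-\i\partial_sa_0)\varphi+(-c_1/N+\bar xua_1-\i\partial_sa_1)e+o(1)=o(1).
\notag
\end{align}
For $0\le t\le t_1:=s_1/\Delta$ define
\[
\Psi(t)=\sum_j\Phi_j\otimes\e^{-\i tp^2}g_j(t),\qquad
g_j(t)=c_j(\Delta t,p)\e^{-\i D(t,p)}f,
\]
where $D(t,\xi)=\int_0^tU_L(2\xi t')\,\d t'$. The $\xi$-derivatives of $D$ are
$\vO(t/R)$, so
\begin{equation}\label{eq:moments}
\norm{\inp y^kg_j(t)}\le C(1+t/R)^k,\qquad k=1,2 .
\end{equation}

We estimate $(H_L-\i\partial_t)\Psi$. By Taylor's formula
\[
U_L(y+cx)=U_L(y)+\Delta(x/R)u(\Delta y)+\vO(\Delta^2x^2/R),
\]
and the last term contributes $\vO(\Delta^2R)=o(\Delta)$. For
$w\in C_{\rm c}^\infty(\R)$, Fourier inversion and the Weyl relations give
\[
\norm{(w(\Delta y)-w(2\Delta tp))\e^{-\i tp^2}g}
\le C\Delta(\norm{yg}+\Delta t\norm g).
\]
By \eqref{eq:moments} and \eqref{eq:scales} we can therefore replace $y$ by
$2tp$ in the first two terms, at the cost
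$C(\Delta/R+\Delta^2)(1+t_1/R)=o(\Delta)$. The term $U_L(2tp)$ is cancelled by
$\partial_tD$, and \eqref{eq:res} applies to what is left.

It remains to estimate $U(y+cx)\Psi(t)$. For $t\ge t_0$ with $t_0$ large, on the
support of $U(y+cx)$ either $y\le\xi_0t$ or $cx\le-\xi_0t/2$. By
\eqref{eq:nsp}, \eqref{eq:moments} and Lemma \ref{lem:well} 4), this term is
$\vO(t^{-2}+R^{-2})$. Integrating in $t$ and using \eqref{eq:scales}, we obtain
\begin{equation}\label{eq:middle}
\norm{\e^{\i t_1H_L}\Psi(t_1)-\e^{\i t_0H_L}\Psi(t_0)}\le C/t_0+o(1).
\end{equation}

{\bf III} (the two ends). We have $D(t_1,\xi)=b'/\xi$ with
$b'=\vO((R\Delta)^{-1})$. Put $b_L=b-b'$ and $g=\e^{\i b_L/p}f$. By
\eqref{eq:adia},
\[
\norm{\Psi(t_1)-\varphi_L\otimes\e^{-\i t_1p^2}g}\le\epsilon\norm f+o(1).
\]
For $t\ge t_1$ the potential $(U+U_L)(y+cx)$ is supported where
$y+cx\le\xi_0t/2$. As in Step II, its action on
$\varphi_L\otimes\e^{-\i tp^2}g$ has norm at most $Ct^{-2}(R\Delta)^{-2}$. The
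integral over $[t_1,\infty)$ is $\vO((\Delta R^2)^{-1})=o(1)$. So
$\e^{\i t_1H_L}\Psi(t_1)$ is within $\epsilon\norm f+o(1)$ of $\Omega_{H_L}g$.

For fixed $t_0$ we have $\Psi(t_0)\to\varphi\otimes\e^{-\i t_0p^2}f$ and
$\norm{H_L-H}\to0$ as $L\to\infty$. We let $L\to\infty$ and then $t_0\to\infty$
in \eqref{eq:middle}.
\end{proof}

\subsection{Completing the proofs of Theorems \ref{thm:B} and \ref{thm:sharp}}

Let $\varphi_1>0$ be smooth and normalized with $\varphi_1''=v\varphi_1$ for
$|x|\ge1$. Put $V_1=\varphi_1''/\varphi_1$, $U_1=0$ and $\beta_1=0$. Fix a
sequence $f_k$ with $\hat f_k\in C_{\rm c}^\infty(\R_+)$ which is dense in the
unit sphere. Suppose $H_n$, $\varphi_n$ and $\beta_n\in\R$ have been
constructed, and put $\Omega_n=\Omega_{H_n}\e^{\i\beta_n/p}$.

First choose $t_n\ge n$, larger than its predecessors, such that
$\norm{x\varphi_n}\le t_n/n$ and
\begin{equation}\label{eq:tn}
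\norm{\e^{-\i t_nH_n}\Omega_nf_k
-\varphi_n\otimes\e^{-\i t_np^2+\i\beta_n/p}f_k}\le1/n\quad\text{for }k\le n.
\end{equation}
Choose $x_*\ge n$ such that $V_n=v$ on $[x_*,\infty)$ and
$\int_{-\infty}^{x_*}\varphi_n^2\ge1/2$. Apply Lemma \ref{lem:step} with $K=n$
and $\epsilon=2^{-n-1}$ to the functions $\e^{\i\beta_n/p}f_k$, $k\le n$. Put
$H_{n+1}=H_L$, $\varphi_{n+1}=\varphi_L$ and $\beta_{n+1}=\beta_n+b_L$. For $L$
large,
\begin{equation}\label{eq:cauchy}
\norm{(\Omega_{n+1}-\Omega_n)f_k}\le2^{-n}\quad(k\le n),\qquad
\norm{H_{n+1}-H_n}\le2^{-n}/t_n .
\end{equation}

On the support of $U_L$ the variable $y$ is comparable to $1/\Delta\gg L$. There
\[
|U_L^{(k)}(y)|\le C_{k,n}R^{-1}\Delta^{-\mu}\inp y^{-\mu-k}.
\]
By \eqref{eq:crit} and Lemma \ref{lem:well} 1),
\[
R^{-1}\Delta^{-\mu}\asymp(K^2\eta)^{-\mu}\le\Lambda(L)^\mu=o(\Lambda(L)).
\]
So for large $L$ the function $U_L$ obeys \eqref{eq:UV} with $C_k=1$ for
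$k\le n$, and it is supported to the right of $\supp U_n$. We can also arrange
that $V_L-v$ obeys \eqref{eq:UV} on $[x_*,x_*+1]$ with $C_k=1$ for $k\le n$.
Finally we take $L$ so large that $\norm{\Phi_0}^2\ge1+N^2/2$ and
$\norm{\Phi_0}_{L^2(-\infty,n)}\le2$. This completes the inductive step.

The potentials $V_n$ and $U_n$ are eventually constant on each bounded set, and
their limits $V$ and $U$ obey \eqref{eq:UV}. By \eqref{eq:cauchy}, $\Omega_n$
converges strongly to an isometry $\Omega$, which has the intertwining property.
Since $N\asymp n$ in step $n$, we have $\varphi_n\to0$ weakly.

{\it Existence of the wave operators.} Zero is not an eigenvalue of the
sub-Hamiltonian with potential $U$, because $U=0$ on $\R_-$. The zero-energy
solution for $V$ which equals $\varphi_1$ near $-\infty$ coincides, to the left
of the point $x_*$ of step $n$, with $\pm\varphi_n$ times the product of the
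earlier norms $\norm{\Phi_0}$. These products are unbounded, so this solution is
not in $L^2$. There are no positive eigenvalues. Hence all two-body
eigenfunctions decay exponentially, and the limits \eqref{eq:wave} exist by
Cook's method, cf.\ \cite[Chapter 6]{DG}.

{\it Orthogonality.} By \eqref{eq:tn} and \eqref{eq:cauchy}, for each $k$,
\[
\norm{\e^{-\i t_nH}\Omega f_k-\varphi_n\otimes g_n}\to0
\]
with unit vectors $g_n$. We compute $\inp{\Omega f_k,W_\alpha^+g}$ along the
times $t_n$. If $u^\alpha$ is an eigenfunction of $p_x^2+V$, the result is at
most $\lim|\inp{\varphi_n,u^\alpha}|\,\norm g=0$. For any other channel take
$\hat g\in C_{\rm c}^\infty(\bX_a')$. By stationary phase, the comparison state
in \eqref{eq:wave} is then asymptotically supported where $|x|\ge\epsilon't$,
for some $\epsilon'>0$. Since $\norm{x\varphi_n}/t_n\to0$, the result is again
zero. This proves Theorem \ref{thm:B}.

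The first assertion of Theorem \ref{thm:sharp} follows with
$\Lambda(t)=\log(\e+t)$. For the second, let $F$ be the unitary change of
variable $\lambda=\xi^2$. The ranges of $\Omega$ and of the $W^+_\alpha$ are
mutually orthogonal and reduce $H$. So for each $\psi\in L^2_\infty$ and almost
every $\lambda>0$,
\[
\sum_\alpha\norm{\Gamma^+_\alpha(\lambda)\psi}^2+|(F\Omega^*\psi)(\lambda)|^2
\le\inp{\psi,\delta(H-\lambda)\psi}.
\]
If $\psi$ runs through a countable set which is dense in $L^2$, the functions
$F\Omega^*\psi$ are dense in $L^2(\R_+)$. Their common zeros therefore form a
null set, and \eqref{eq:Parseval} fails almost everywhere.\qed

\appendix

\section{Commutator estimates}\label{app:comm}

We prove Lemma \ref{lem:mono}. Write $s=r^\delta$, $t=t_n$, $w=t\nabla\ell$,
$A=A_n$ and $h=h_\kappa$. Estimates are uniform in $n$ and $\kappa$ unless
stated otherwise. By \eqref{eq:exp},
\[
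\delta>0.73,\quad\sigma<0.27,\quad\gamma>0.46,\quad
\delta(1+\mu)>\delta(1+\delta)=2-\delta>1+\sigma .
\]

Let $\fD^k(\tau)$ be the class of differential operators of degree at most $k$
whose coefficients obey $\partial^\alpha c=\vO(r^{\tau-\delta|\alpha|})$. The
commutator of elements of $\fD^k(\tau)$ and $\fD^l(\tau')$ lies in
$\fD^{k+l-1}(\tau+\tau'-\delta)$. We use the derivation
\[
\bD G:=(\lambda+c)\,\i[G,P]=P\,\i[H_a,G]\,P .
\]
Note that $\i[H_a,P^2GP^2]=P(\bD G)P$.

{\bf I} (the first commutator). With $z=x^a/s$ we have
\[
\nabla\ell=(\nabla\varrho)(z)+\varrho_*(z)\nabla s,\qquad
\ell''=\mathcal H+\varrho_*(z)s'',\qquad
\mathcal H=s\,(\nabla z)^{\rm T}\varrho''(z)\nabla z\ge0 .
\]
Since $\partial^\alpha z=\vO(s^{-1}r^{1-|\alpha|})$, it follows that
$\partial^\alpha\ell=\vO(s^{1-|\alpha|})$ for $|\alpha|\ge1$, that
$\partial^\alpha\mathcal H=\vO(s^{-1-|\alpha|})$, and that all derivatives of
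$\varrho_*(z)$ are bounded. Thus $A\in\fD^1(\sigma)$ and $h\in\fD^0(0)$.

Let $\nu=t^{-1}\,\d t/\d r=\sigma r^{-1}(1+r/n)^{-1}$. Then
\[
\i[p^2,A]=4p\cdot t\ell''p+2p\cdot\nu(\nabla r\otimes w+w\otimes\nabla r)p
-\Delta\operatorname{div}w .
\]
For $b\le a$ we have $[V_b,A]=[V_b,M[\pi^bw]]$, where
\[
\pi^bw=t\,\pi^b(\nabla\varrho)(z)+\delta\,t\,\varrho_*(z)r^{\delta-2}x^b .
\]
The first term is supported where $|x^b|\ge s/2$. By Condition \ref{cond} the
two terms contribute with the orders $\sigma-\delta(1+\mu)$ and
$\sigma+\delta-2$, both less than $-1$. For $V^b_{\rm sr}$ one opens the
commutator and uses that $\inp{x^b}^{1+\mu}V^b_{\rm sr}$ maps $H^k$ to $H^{k-2}$
for $0\le k\le2$. Altogether
\begin{gather}\label{eq:first}
\i[H_a,A]=K+N+S,\\
K=4p\cdot t\mathcal Hp\in\fD^2(-\gamma),\qquad
N=\Re(B\nu A)\in\fD^2(\sigma-1),\notag
\end{gather}
where $K\ge0$ and $S$ is short-range from $H^2$ to $H^{-1}$ and from $H^1$ to
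$H^{-2}$. For fixed $n<\infty$ the coefficients of $A$ are bounded and
$\nu=\vO(r^{-2})$. Then $N$ is short-range, and $\bD A\equiv PKP\ge0$.

{\bf II} (higher commutators). By \eqref{eq:first}, $\ad_AP$ has order $-\gamma$
from $L^2$ to $H^1$ and from $H^{-1}$ to $L^2$. The commutator of $A$ with
$P(K+N)P$ has order $-2\gamma<-\delta$. Opening the commutator of $A$ with $PSP$
shows that it has order $\sigma-1<-\delta$. Hence $\ad_A^2P=\vO(r^{-\delta})$.
By Leibniz' rule
\begin{equation}\label{eq:higher}
\ad_A^2(PKP)=\vO(r^{-\delta-\gamma})\equiv0,\qquad
\ad_A(PNP)=\vO(r^{\sigma-1-\gamma})\equiv0 .
\end{equation}

{\bf III} (regularity). The commutators of $A$ with $P$, $PBP$ and elements of
$\fD^0(0)$ have order $-\gamma$. By \eqref{eq:HS} the same holds for $F(A)$.
Elements of $\fD^0(0)$ commute with $P$ and $PBP$ modulo $\vO(r^{-\delta})$. For
a symbol $\varphi$ of order $\tau$, both $[\varphi,P]$ and $[\varphi,F(A)]$ have
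order $\tau+\sigma-1$. For $\varphi=W_j$ this is less than $-1$.

For a product $G$ of the operators in question, the identity
\[
P[B,G]P=[PBP,G]-[P,G]BP-PB[P,G]
\]
shows that $[B,PGP]$ has negative order. This proves 1). For $n<\infty$ the
operator $PAP$ is regular and $[W_j,PAP]\equiv0$, so 3) follows from Step I.

{\bf IV} (terms containing $B$). Let $G$ be regular. Since
$B\ge\chi(B)^2B$, and since the bounded operators $G^*$ and $G^*BG$ commute with
$\chi(B)$ modulo negative order,
\[
G^*BG\ge\chi(B)G^*BG\chi(B)+\vO(r^{-\epsilon})
\ge-C\chi(B)^2+\vO(r^{-\epsilon}).
\]
Multiplying by $r^{-1/2}$ on both sides and commuting, we get
\begin{equation}\label{eq:Bterm}
\inp{v,G^*r^{-1/2}Br^{-1/2}Gv}\ge-CE(v).
\end{equation}

{\bf V} (the operators $\Psi_n$). Let $F=\theta^2$, $f=(F')^{1/2}$ and
$f_1(\tau)=(\tau F'(\tau))^{1/2}$. Put $T=P\nu^{1/2}B\nu^{1/2}P$. Then
$T=\vO(r^{-1})$, $\ad_AT\equiv0$ and $PNP\equiv TA$. Since
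$\bD F(A)=\vL_F(\bD A)$, it follows from \eqref{eq:HS} and \eqref{eq:higher}
that
\begin{equation}\label{eq:DF}
\bD F(A)\equiv f(A)PKPf(A)+f_1(A)Tf_1(A).
\end{equation}
Multiply by $P$ on both sides. The first term is non-negative. The second is
covered by \eqref{eq:Bterm} with $G=(r\nu)^{1/2}Pf_1(A)P$. So $\Psi_n$ is
increasing.

{\bf VI} (the operators $\Psi'_\kappa$). Now $A=A_\infty$. We have
\[
-\bD\big(h\bar\theta(A)^2h\big)=h\big(\bD F(A)\big)h
-2\Re\big((\bD h)\bar\theta(A)^2h\big).
\]
The first term is treated by \eqref{eq:DF} as before. For the second, put
$y=\ell/(\kappa r^{\delta'})$. Then
\begin{gather*}
\bD h=P\Re(\varphi_1A-\varphi_2B)P,\\
\varphi_1=\kappa^{-1}r^{-\delta'-\sigma}\theta'(y),\qquad
\varphi_2=\delta'r^{-1}y\theta'(y).
\end{gather*}
The operators $P\varphi_1AP$ and $P\varphi_2BP$ have the orders $-\delta'$ and
$-1$. Each commutation of the factors gains at least $\gamma$, and
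$\delta'+\gamma>1$. With $\varphi_3=(\varphi_1h)^{1/2}$ and
$\varphi_4=(\varphi_2h)^{1/2}$ we therefore have
\[
-\Re\big((\bD h)\bar\theta(A)^2h\big)\equiv
-P\varphi_3A\bar\theta(A)^2\varphi_3P
+\bar\theta(A)P\varphi_4B\varphi_4P\bar\theta(A).
\]
Since $A\bar\theta(A)^2\le2$, the first term is at least $-2P\varphi_3^2P$. This
is short-range because $\delta'+\sigma>1$. After multiplication by $P$ on both
sides, the second term is covered by \eqref{eq:Bterm} with
$G=r^{1/2}\varphi_4P\bar\theta(A)P$. This proves 2).\qed

\section{Zero-energy analysis}\label{app:ode}

We prove Lemma \ref{lem:well}. Changing signs if necessary, we assume that
$\varphi>0$ on $[x_*,\infty)$. Put $\ell_0=L^{(1+\mu)/3}$,
$\ell_1=R^{(1+\mu)/3}$ and $T=R^{1+\mu/2}$.

{\bf I} (the barrier). On $[x_*,L]$ consider the equation
$f''=v\,\mathsf s(x/L)f$, whose coefficient is non-negative. Let $f_1,f_2$ be
the solutions with
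\[
f_1(x_*)=\varphi(x_*),\quad f_1(L)=0,\qquad
f_2(x_*)=0,\quad f_2'(x_*)=1/\varphi(x_*).
\]
Both are convex and non-negative, $f_1$ is decreasing and $f_2$ is increasing.
Their Wronskian is $1$, so $\tau:=-f_1'(L)=1/f_2(L)$.

On $[x_*,L/2]$ we have $f_1=\varphi+k_Lf_2$ for some number $k_L$. At $x=L/2$ we
have $f_1>0>f_1'$ and $f_2\le Lf_2'$. Therefore
$|k_L|f_2(L/2)\le\varphi(L/2)+L|\varphi'(L/2)|$. It follows that $k_L$, $\tau$
and $\sup_{[x_*,L]}|f_1-\varphi|$ are $\vO(L^{-\infty})$. On $[L-\ell_0,L]$ the
coefficient is $\vO(\ell_0^{-2})$, so the Riccati equation gives
$0<f_2'(L)/f_2(L)\le C/\ell_0$.

Let $\zeta(x)=\theta(x-x_*+1)$, and define
\[
\Delta=\tau^2\ell_0/\eta,\qquad\varphi_D=\varphi+\zeta(f_1-\varphi),\qquad
\Phi_0=\varphi_D+\Delta\zeta f_2\qquad\text{on }(-\infty,L].
\]
Define $V_L=\Phi_0''/\Phi_0$ on $[x_*,x_*+1]$, and elsewhere as in 2) of the
lemma. Then 2) holds, $\Delta=\vO(L^{-\infty})$, and $h_L\Phi_0=0$ for $x<L$.
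Moreover $\Phi_0-\varphi=\vO(L^{-\infty})$ on $[x_*,L]$, and
\begin{equation}\label{eq:atL}
\Phi_0(L)=\Delta/\tau,\qquad
\Big|\frac{\Phi_0'(L)}{\Phi_0(L)}\Big|
=\Big|\frac{f_2'(L)}{f_2(L)}-\frac\eta{\ell_0}\Big|\le\frac C{\ell_0}.
\end{equation}
We continue $\Phi_0$ to $x>L$ as a solution.

{\bf II} (the well). Define $R_0$ by $R_0^{1+\mu/2}=K^2\eta/\Delta$, and let
$R\in[R_0,2R_0]$. This gives 1). On $[L+\ell_0,R-\ell_1]$ put
$k=(-V_L)^{1/2}$, and extend $k$ to $[L,R]$ by constants. On the two end
intervals $k\asymp1/\ell_0$ and $k\asymp1/\ell_1$, respectively. Since $L$ and
$R$ are simple zeros of $V_L$, direct estimation gives
\[
|k'|\le Ck^2,\qquad\int_{L+\ell_0}^{R-\ell_1}k^{-1/2}|(k^{-1/2})''|\,\d x\le C,
\qquad\int_L^Rk^{-1}\d x\asymp T .
\]

The Liouville--Green error bound \cite[Chapter 6]{Ol} applies on the middle
interval. On each end interval, rescaling to unit length gives an equation with
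bounded coefficient. So for every real solution $f\neq0$ of $h_Lf=0$:
\begin{itemize}
\item $kf^2+k^{-1}(f')^2$ is comparable on $[L,R]$ to a constant $\vE_f$;
\item $\int_L^Rf^2\asymp\int_{R/4}^{R/2}f^2\asymp T\vE_f$;
\item $f$ has $\pi^{-1}\int_{2L}^Rk\,\d x+\vO(1)$ zeros in $[2L,R]$.
\end{itemize}

Consider the solution which equals $\varphi$ for $x\ge2R$. It has no zeros in
$[R,\infty)$, and its number of zeros in $[2L,R]$ is asymptotic to a positive
multiple of $R^{1-\mu/2}$. Its Pr\"ufer angle at $2L$ is continuous in $R$, and
it varies by more than $\pi$ as $R$ runs through $[R_0,2R_0]$. The Cauchy data
of $\Phi_0$ at $2L$ do not depend on $R$. So we can fix $R$ such that the two
solutions are proportional. Then $\Phi_0\in L^2$.

By \eqref{eq:atL}, $\vE_{\Phi_0}\asymp\Phi_0(L)^2/\ell_0=\Delta/\eta\asymp
K^2/T$. Define $N>0$ and $e$ by $1_{[L,R]}\Phi_0=Ne$ and $\norm e=1$. Then
$N\asymp K$ and $\bar x\asymp1$.

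On $[R,\infty)$ the function $|\Phi_0|$ decreases,
$\Phi_0(R)^2\le C\ell_1\vE_{\Phi_0}$, and
\[
\int_R^\infty V_L\Phi_0^2\le|\Phi_0(R)\Phi_0'(R)|\le C\vE_{\Phi_0}.
\]
Also $V_L\ge\ell_1^{-2}/C$ on $[R+\ell_1,3R]$, and
$-\Phi_0'/\Phi_0\asymp x^{-\mu/2}$ for $x\ge2R$. Hence
\[
\int_R^\infty\inp{x/R}^4\Phi_0^2\le C\ell_1^2\vE_{\Phi_0}
\le CK^2\ell_1^2/T\to0 .
\]
This proves the assertions on $\Phi_0$.

{\bf III} (the correctors). For $f\in L^2(L,R)$ let $\vG f$ be the decaying
solution of $h_Lz=f$ on $(L,\infty)$ with $z(L)=0$, extended by zero. To
estimate it, first solve by variation of constants from the right, using a
fundamental system with $\vE\asymp1$. This gives a solution $z_0$ which vanishes
for $x\ge R$ and obeys $|z_0|\le Ck^{-1/2}T^{1/2}\norm f$ on $[L,R]$. Then
$\vG f=z_0-z_0(L)\Phi_0/\Phi_0(L)$ for $x>L$. Since
$\vE_{\Phi_0}\asymp\Phi_0(L)^2/\ell_0$, Step II yields
\begin{equation}\label{eq:G}
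\norm{\inp{x/R}^2\vG f}\le CT\norm f .
\end{equation}
On $\R$ we have $h_L\vG f=f-(\vG f)'(L+)\delta_L$. Pairing with $\Phi_0$ and
using \eqref{eq:atL}, we find
\begin{equation}\label{eq:hG}
h_L\vG f=f-(\tau/\Delta)\inp{\Phi_0,f}\,\delta_L .
\end{equation}
Since $(x/R-\bar x)e\perp\Phi_0$ and $\Delta T\to0$, the function
$\Phi_2=\Delta\vG((x/R-\bar x)e)$ has the required properties.

Extend $\varphi_D$ by zero for $x>L$. As
$\varphi_D=\Phi_0-\Delta\zeta f_2$ for $x<L$,
\[
h_L\varphi_D=\Delta\big(g+o(1)\big)-\tau\delta_L,\qquad
g=2\zeta'f_2'+\zeta''f_2 .
\]
The function $g$ does not depend on $L$, and integration by parts gives
$\inp{\varphi,g}=\varphi f_2'-\varphi'f_2=1$. So $\varphi-g$ is orthogonal to
the kernel of $p^2+V$ and lies in the closure of its range. We can therefore
choose real $\chi_L\in C_{\rm c}^\infty(-L/2,L/2)$ with
$\norm{\inp x^2\chi_L}\le L$ and $(p^2+V)\chi_L\to\varphi-g$. By 2), also
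$h_L\chi_L\to\varphi-g$. Define
\[
\Phi_1=\varphi_D+\Delta\chi_L-\vG(\Delta e/N).
\]
By \eqref{eq:hG}, $h_L\vG(\Delta e/N)=\Delta e/N-\tau\delta_L$. The delta
functions cancel, so $\Phi_1\in H^2$ and
$h_L\Phi_1=\Delta(\varphi-e/N+o(1))$. By \eqref{eq:G},
$\Phi_1=\varphi+o(1)$. Finally, on $\R_-$ we have $\Phi_0=\varphi$,
$\Phi_1=\varphi+\Delta\chi_L$ and $\Phi_2=0$, which gives 4).\qed

\end{document}
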